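# Distances in the free factor complex are computable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ascari used a refinement of Whitehead's algorithm to decide whether two vertices of the free factor complex are at distance 1, 2 or 3, and at distance 4 in a special case. He left open whether the distance can be computed in general. We give an algorithm that computes the exact distance, and a geodesic, between any two vertices in every rank n ≥ 3.

## 1. Introduction

Let F be free of rank n ≥ 3. The vertices of the *free factor complex* FF_n are the conjugacy classes of nontrivial proper free factors of F. Two classes are adjacent if a representative of one is properly contained in a representative of the other. We write d for distance in the 1-skeleton. This graph is connected but not locally finite, so an exhaustive search gives only upper bounds on d.

**Previous results.** Bestvina and Feighn [BF14] proved that FF_n is hyperbolic and that folding paths project to unparametrised quasi-geodesics. This describes d only coarsely. The best exact result I know is due to Ascari [A, §6]. He decides whether d(H,K) equals 1, 2 or 3, and whether it equals 4 when H or K has rank n−1. He records the general problem as open. In the related ellipticity graph of Kapovich and Lustig, distance 2 is decidable [St99, BK].

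**New results.**

**Theorem A.** *There is an algorithm which, given n ≥ 3 and generators of nontrivial proper free factors H and K of F, computes d(H,K) and a geodesic from H to K in FF_n.*

The algorithm rests on an extension of Whitehead's cut vertex criterion to chains of arbitrary length.

A family of elements and subgroups of F is *separable* if there is a decomposition F = U∗V, with U,V ≠ 1, such that each member is conjugate into U or V. An *anchor* is a nontrivial subgroup that is either a proper free factor or a cyclic subgroup of a proper free factor. A *chain of length m* between anchors P and Q is a sequence c_0,…,c_m of nontrivial elements such that c_0 is conjugate into P, c_m is conjugate into Q, and each pair {c_{i−1},c_i} is separable.

A *line* is a two-point subset of ∂F. In each basis it spells a bi-infinite reduced word. A set of lines is *thin* if, in every basis, its Whitehead graph is disconnected or has a cut vertex. Let Λ(P) be the set of lines that have a translate contained in ∂P.

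**Theorem B.** *Let P and Q be anchors and let m ≥ 0. There is a chain of length m between P and Q if and only if there are lines λ_0,…,λ_m such that λ_0 ∈ Λ(P), λ_m ∈ Λ(Q), and each pair {λ_{i−1},λ_i} is thin.*

The second condition is a closed condition on a compact space, so its failure has a finite certificate. This supplies the missing lower bounds on d.

**Corollary C.** *For each n ≥ 3, all distances in the ellipticity graph of F are computable, and the stable translation length on FF_n of a given element of Out(F) can be computed to any prescribed accuracy.*

Termination is proved by compactness, and I obtain no explicit bound on the running time.

Passing from paths to their limiting laminations is inspired by the Kobayashi–Luo argument that the curve complex has infinite diameter. The main work is to go back from laminations to group elements without lengthening the path. This occupies Sections 3–5.

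## 2. Preliminaries

### Graphs and trees

Fix a basis X of F, with rose R and Cayley tree T. For a nontrivial finitely generated subgroup P, let T^P be its minimal subtree and core(P) = T^P/P.

Actions on simplicial trees have no inversions. A *free splitting* is such an action with trivial edge stabilisers, finitely many edge orbits and no global fixed point. For a finitely generated free group, its vertex stabilisers are proper free factors and fall into finitely many conjugacy classes. A family is separable exactly when all its members are elliptic (fix a point) in one free splitting of F. The word "cyclic" includes the trivial group.

A *marked graph* is a finite connected graph G without vertices of valence one, with π_1G identified with F. Its universal cover is G̃, and vol(G) is its number of edges. A *natural edge* is a maximal path whose interior vertices have valence two. There are at most 3n−3 natural edges.

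A *labelled graph* is a marked graph whose marking is given by a homotopy equivalence f: G → R sending edges to edges. Paths in G then carry words in X^{±1} as labels. We also write f for the equivariant lift G̃ → T.

We need the following standard form of bounded cancellation (compare [BFH97]).

**Lemma 2.1.** *Let G be a labelled graph.*

*(a) For vertices u,v of G̃, every point of f([u,v]) is at distance less than vol(G) from [f(u),f(v)]. The same holds for a line in G̃ and the corresponding line in T.*

*(b) Suppose f is injective on lines ℓ and ℓ′, and their images share a segment [z,z′]. If a point of ℓ maps into [z,z′], at distance at least vol(G) from both z and z′, then it lies on ℓ′.*

*Proof.* The map f is a composition of vol(G)−n Stallings folds [St83], each a homotopy equivalence. In the universal cover, the preimage of a vertex under one such fold has diameter at most 2. If the image of a geodesic strays a distance D from the geodesic between its endpoints, then two vertices at distance at least 2D have the same image. So D ≤ 1 for one fold. These bounds add under composition, which proves (a). The statement for lines follows by taking limits.

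For (b), let [u,v] ⊂ ℓ and [u′,v′] ⊂ ℓ′ map onto [z,z′]. Then [u,v] ⊂ [u,u′] ∪ [u′,v′] ∪ [v′,v]. By (a), the given point lies in neither [u,u′] nor [v′,v]. ∎

### Laminations

A line is realised as a bi-infinite geodesic in G̃ for every marked graph G. The sets of lines containing a given finite segment form a basis for a topology, which does not depend on G.

A *lamination* is a nonempty closed F-invariant set of lines, called its *leaves*. For example, Λ(P) is a lamination. It consists of the lines whose words can be read in core(P). A lamination is *minimal* if it contains no smaller one, and *periodic* if it is the orbit of the axis of an element. We use four elementary facts.

**(L1)** Every lamination contains a minimal one. If L is minimal and σ is a segment of a leaf in G̃, then every sufficiently long segment of every leaf contains a translate of σ. For distinct minimal laminations L and L′, the overlaps in T between leaves of L and leaves of L′ have bounded length. All three statements follow from compactness.

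**(L2)** If an endpoint of a leaf of a minimal lamination is fixed by some g ≠ 1, then the lamination is periodic. Indeed, translates of that leaf by powers of g accumulate on the axis of g.

**(L3)** Each line lies in the boundary of a smallest free factor, its *support*, which may be F. This is because an intersection of free factors A,B is a free factor, with boundary ∂A ∩ ∂B. Since Λ(A) is closed, the leaves of a minimal lamination L have conjugate supports. We denote any one of them by A(L). The support of the axis of c is the smallest free factor containing c.

**(L4)** Let E be a nonempty set of edges of a marked graph G, none of them crossed by the minimal lamination L. Collapsing all edges of G̃ not lying over E gives a free splitting in which A(L) is elliptic. Indeed, a leaf lies in a collapsed subtree, and the stabiliser of that subtree is a free factor acting cocompactly on it.

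The *Whitehead graph* of a set of lines Λ at a vertex v of G has as vertices the oriented edges starting at v. Two of them, a and b, are joined if the projection of some line of Λ contains the path āb. For the rose of a basis Y we write Wh_Y(Λ). We call a graph *2-connected* if it is connected and has no cut vertex.

Thus Λ is thin when no Wh_Y(Λ) is 2-connected. Subsets of thin sets are thin. Replacing Λ by the closure of FΛ does not change its Whitehead graphs.

### Quoted theorems

**(W) Whitehead's lemma** [Wh, St99, HW]. The axes of a finite separable set of nontrivial elements form a thin set. This holds in every rank at least 2.

**(H) Hall's theorem** [H]. Finitely generated subgroups of F are closed in the profinite topology.

**(CM) Compactness of small actions** [CM, §§4–5]. Let W be a finitely generated nonabelian free group. Let ‖·‖_k be nonzero translation length functions of actions of W on simplicial trees with trivial edge stabilisers. After passing to a subsequence, there are μ_k > 0 such that ‖·‖_k/μ_k converges pointwise to the length function of a minimal action on an ℝ-tree with cyclic arc stabilisers and no global fixed point.

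**(R) The relative Rips theorem.** Suppose W acts on an ℝ-tree as in the conclusion of (CM), and finitely many given finitely generated subgroups are elliptic. Then W has a nontrivial one-edge splitting over a cyclic group in which these subgroups are elliptic.

Statement (R) is the free group case of [BF95, §9], stated in relative form in [GL, Theorem 9.4]. The action is stable because ascending chains of cyclic subgroups of W terminate. The edge group given by that theorem is virtually solvable, hence cyclic here.

## 3. Unfolding thin laminations

A *carrier* of a set of lines Λ is a labelled graph G such that f: G̃ → T is injective on every line of Λ. The rose R is always a carrier.

**Definition.** Let L and L′ be distinct minimal laminations. We say that L *dominates* L′ if there are carriers G_k of L ∪ L′, with vol(G_k) → ∞, such that L crosses a longest natural edge e_k of G_k.

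In this situation

$$\operatorname{vol}(G_k)\le (3n-3)\,|e_k|, \qquad\text{so}\qquad |e_k|\to\infty. \tag{1}$$

A periodic lamination dominates nothing, because its loop has the same length in every carrier.

The move in the next proof is a graph version of Ascari's fine Whitehead move; see also [HW]. It changes the marked graph without creating cancellation along any leaf.

**Proposition 3.1.** *Let L and L′ be distinct minimal laminations with L ∪ L′ thin. Then {A(L),A(L′)} is separable, or one of L and L′ dominates the other.*

*Proof.* Assume the supports are not separable, and let G be any carrier of Λ = L ∪ L′. We construct a carrier with one more edge.

*Every Whitehead graph of Λ in G is connected.* Otherwise, partition the oriented edges at some vertex into two nonempty sets with no Whitehead edge between them. Split the vertex accordingly and join the two halves by a new edge. No leaf crosses the new edge, so (L4) makes the supports separable.

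*Some Whitehead graph has a cut vertex.* Suppose not, and forget the vertices of valence two. We claim that collapsing an edge e with distinct endpoints u and v preserves 2-connectedness of all Whitehead graphs.

Let Γ_u and Γ_v be the graphs at u and v. The graph at the new vertex contains the connected graphs Γ_u−e and Γ_v−ē, which cover its vertices. By following a leaf across e, we see that each neighbour of e in Γ_u is joined to Γ_v−ē. So the new graph is connected. Now delete a vertex x, say from Γ_u−e. Every remaining vertex of Γ_u−e is joined to e in Γ_u−x, and so is still joined to Γ_v−ē. This proves the claim.

Collapsing a maximal tree now gives a basis whose Whitehead graph is 2-connected, contrary to thinness.

*Unfolding.* Let a be a cut vertex of the Whitehead graph at v. Partition the other oriented edges at v into nonempty sets Z_1 and Z_2 with no Whitehead edge between them. Replace v by two vertices v_1 and v_2, attaching the half-edges of Z_i at v_i. Replace a by edges a_1 and a_2 with the same label as a. The edge a_i starts at v_i, and both end where the terminal half-edge of a is now attached.

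The new graph G′ is connected and has no vertex of valence one. Folding a_1 with a_2 is a homotopy equivalence G′ → G, since v_1 ≠ v_2. Every leaf lifts to G′: lift a crossing of a to a_i when the adjacent half-edge at the origin of a belongs to Z_i. Hence G′ is a carrier of volume vol(G)+1.

Starting from R, we obtain carriers of unbounded volume. Their Whitehead graphs are connected, so every natural edge is crossed by L or L′. One of the two therefore crosses a longest natural edge infinitely often. ∎

## 4. The subgroup of a dominating lamination

Fix a minimal lamination L and a leaf ℓ_0. For N ≥ 1, let ∼_N be the equivalence relation on leaves generated by sharing a segment of length N in T. Let W(N) be the stabiliser in F of the class of ℓ_0. These groups decrease with N. Put

$$W=\bigcap_N W(N).$$

They are analogues of the return groups of symbolic dynamics; compare [GGLS]. The point of the definition is that W depends only on L and ℓ_0.

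Call p ∈ F *peripheral* if there are ξ_0,…,ξ_r ∈ ∂F, with r ≥ 1, such that ξ_r = pξ_0 and each {ξ_{i−1},ξ_i} is a leaf of L.

**Proposition 4.1.** *Suppose L dominates L′.*

*(a) The group W is finitely generated, nonabelian, and conjugate into A(L). There is a W-invariant open subset Ω of L which contains ℓ_0 and whose leaves lie in T^W.*

*(b) There is a free splitting Σ of W with the following properties.*

- *(i) Every nontrivial element of W that is elliptic in Σ is peripheral.*
- *(ii) If c ∈ W and all vertex stabilisers of Σ are elliptic in a common free splitting of W, then {c,A(L′)} is separable in F.*

*Proof.* Take G_k and e_k as in the definition of domination.

**Step 1: a subsequence with constant combinatorics.** After passing to a subsequence, we may identify the G_k by homeomorphisms so that each natural edge is either *short*, with label independent of k, or *long*, with length tending to infinity. We may also assume that e_k is a fixed long edge, and that the set of long edges crossed by L is independent of k. Call these edges and their lifts *active*. By (L1), after discarding finitely many k, no active edge is crossed by L′.

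A *passage* in G_k is a subpath āβb of a leaf of L, where a and b are active and β is a possibly trivial path of short edges.

The lengths of these paths β are bounded independently of k. Otherwise G_1 would contain arbitrarily long paths of short edges whose labels occur in leaves of L. By compactness it would contain a bi-infinite such path. That path would realise a leaf of L avoiding e_1, contrary to (L1).

There are therefore only finitely many possible passages. Pass to a further subsequence so that the set of passages is independent of k.

**Step 2: blocks.** Call two active edges of G̃_k *linked* if they are the first and last natural edges of a lift of a passage. A *block* is a class of the equivalence relation generated by linking.

All active edges on a leaf belong to one block, and we say the leaf belongs to that block. By (L1), ℓ_0 crosses a translate of every active edge. Hence F acts transitively on blocks. Let V_k be the stabiliser of the block of ℓ_0.

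Linking makes this block the vertex set of a connected, locally finite graph. Two of its vertices in the same F-orbit are in the same V_k-orbit. Thus V_k acts freely on the vertices with finitely many orbits, and is finitely generated. Every leaf in the block stays at bounded distance from a V_k-orbit, so its endpoints lie in ∂V_k.

The homeomorphism G_k → G_j preserves passages. Its lift therefore preserves blocks, and it is equivariant with respect to an automorphism of F. Since F is transitive on blocks,

$$V_j=\varphi(V_k)\quad\text{for some }\varphi\in\operatorname{Aut}(F). \tag{2}$$

**Step 3: V_k = W.** We use an observation due to P. Scott: if V ≤ F is finitely generated, φ ∈ Aut(F) and φ(V) ≤ V, then φ(V) = V. Indeed, in the quotient by any characteristic subgroup of finite index, the images of φ(V) and V are nested and have the same order. So the images agree, and (H) gives equality.

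Fix k. By Lemma 2.1(b) and (L1), for all large N, any two leaves that share a segment of length N in T share an active edge in G̃_k. Hence W(N) ≤ V_k.

Given such an N, choose j so that all active edges of G_j have length at least N. Leaves in one block of G̃_j are then ∼_N-equivalent. Therefore

$$V_j\le W(N)\le V_k .$$

By (2) and Scott's observation, these groups are equal. So V_k = W(N) for all large N, and V_k = W.

Let Ω be the set of leaves in the block of ℓ_0 in G̃_1. It is open and W-invariant, and its leaves lie in T^W. Since L is not periodic, W is not cyclic.

Let A be the support of ℓ_0. It is finitely generated and malnormal, so the intersections T^A ∩ gT^A with g ∉ A have bounded diameter. Every leaf of L lies in a translate of T^A. For large N, the ∼_N-class of ℓ_0 therefore lies in T^A. If w ∈ W, then wℓ_0 ⊂ T^A ∩ wT^A, so w ∈ A. This proves (a).

**Step 4: the tree Σ.** Collapse all natural edges of G̃_1 that are not active, and regard each active edge as a single edge. This gives a free splitting S of F. By (L4), A(L′) is elliptic in S.

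Linked edges are adjacent in S, so each block forms a subtree. Let Σ be the subtree formed by the block of ℓ_0. Its stabiliser is W. It is unbounded and has finitely many W-orbits of edges, so it is a free splitting of W.

*Proof of (i).* Let p ∈ W be nontrivial and fix a vertex v of Σ. Choose an edge a_0 of Σ at v, and a shortest sequence a_0,…,a_r = pa_0 of successively linked edges.

Every a_i is incident to v. Indeed, a sequence of adjacent edges can enter or leave a component of Σ−v only through the one edge of that component at v, and our sequence has no repetitions. Orient the a_i away from v. In G̃_1 we then have lifted passages ā_{i−1}β_i a_i.

Let z_i ∈ F be the image in T of the origin of a_i, and let b_i be the label of β_i. Then z_i = z_{i−1}b_i and z_r = pz_0. Let u_{i,k} be the label of the oriented edge of G_k corresponding to a_i. Its length tends to infinity with k, and u_{r,k} = u_{0,k}.

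The passages do not depend on k, so the reduced word u_{i−1,k}^{−1} b_i u_{i,k} occurs in a leaf of L. By F-invariance, some leaf contains the segment from z_{i−1}u_{i−1,k} to z_i u_{i,k}, and this segment passes through z_{i−1} and z_i.

Along a subsequence, z_i u_{i,k} converges to a point ξ_i ∈ ∂F for every i. Since L is closed, each {ξ_{i−1},ξ_i} is a leaf. Also ξ_r = pξ_0. So p is peripheral.

*Proof of (ii).* Every edge of S lies in exactly one translate of Σ. Replace each translate by the cone on its vertex set. The result is again an F-tree; this is Guirardel's skeleton construction [Gu]. The cone point of Σ has stabiliser W, and the stabilisers of the edges at it are the vertex stabilisers of Σ.

Let Σ* be a free splitting of W in which these groups and c are elliptic. Equivariantly replace the cone points by copies of Σ*, attaching each incident edge at a vertex fixed by its stabiliser. Then collapse all cone edges.

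The resulting F-tree has trivial edge stabilisers. It contains Σ*, so it has no global fixed point. Both c and all vertex stabilisers of S are elliptic in it. In particular, {c,A(L′)} is separable. ∎

## 5. Replacing a lamination by an element

A lamination in a chain may dominate both of its neighbours, through unrelated sequences of carriers. We need one element that works for both neighbours. We find it using a limiting action of W in which every peripheral element is elliptic.

Suppose L dominates L′, with G_k and e_k as in the definition. Let U_k be the free splitting of F obtained from G̃_k by collapsing everything except the lifts of e_k, each of which is given length one. Write ‖·‖_k for translation length in U_k.

**Lemma 5.1.** *If p is peripheral, then ‖p‖_k is bounded independently of k.*

*Proof.* Take ξ_0,…,ξ_r as in the definition. Put ℓ_i = {ξ_{i−1},ξ_i} for 1 ≤ i ≤ r, and ℓ_{r+1} = pℓ_1. For 1 ≤ i ≤ r, the leaves ℓ_i and ℓ_{i+1} share a ray [z_i,ξ_i) in T. By Lemma 2.1(b), in G̃_k they share a point y_i with d_T(f(y_i),z_i) = vol(G_k). Put y_0 = p^{−1}y_r and z_0 = p^{−1}z_r.

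The points y_{i−1} and y_i lie on ℓ_i, and f is isometric on ℓ_i. So the distance from y_0 to py_0 in G̃_k is at most

$$C+2r\operatorname{vol}(G_k),\qquad\text{where } C=\sum_{i=1}^r d_T(z_{i-1},z_i).$$

By (1), the reduced loop representing p crosses e_k at most C + 2r(3n−3) times. ∎

**Lemma 5.2.** *There is no subsequence along which ‖w‖_k is bounded for every w ∈ W.*

*Proof.* We first show that, for each ξ ∈ ∂F, the closed set of leaves with endpoint ξ has empty interior in L. Otherwise all leaves through some leaf segment σ have endpoint ξ. By (L1), ℓ_0 contains gσ for infinitely many g, and for each of them gξ is an endpoint of ℓ_0. So an endpoint of ℓ_0 has nontrivial stabiliser. This contradicts (L2), since L is not periodic. It follows that:

(∗) Every nonempty open subset of L contains arbitrarily many leaves, no two of which share an endpoint.

Now suppose that a subsequence as in the statement exists, and pass to it. Fix a finite generating set of W.

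In a tree, the distance between the axes or fixed sets of two isometries is at most half the translation length of their product. By Helly's property for subtrees, some vertex x_k of U_k is therefore moved a uniformly bounded distance by every generator.

Send a fixed set of representatives of the W-orbits of vertices of T^W to x_k. This defines W-equivariant maps h_k: T^W → U_k that send edges to geodesics of uniformly bounded length.

Choose an edge ε_k of U_k crossed by ℓ_0. Let E_k be the set of edges of T^W whose image under h_k contains ε_k. The stabiliser of ε_k is trivial and T^W/W is finite. Hence |E_k| ≤ M for some M independent of k. We claim:

(∗∗) A leaf ℓ ∈ Ω crosses ε_k if and only if it contains an odd number of edges of E_k.

Indeed, by (L1) the collapse G̃_k → U_k maps ℓ monotonically onto a bi-infinite geodesic. For fixed k, the path h_k(ℓ) stays at bounded distance from this parametrised geodesic, because both maps are at bounded distance from an orbit map of W. So h_k(ℓ) runs between the same two ends. It crosses ε_k an odd number of times exactly when ε_k separates those ends. This proves (∗∗).

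Pass to a subsequence on which E_k is a union of a fixed number of clusters, with bounded diameters and with mutual distances tending to infinity. By (∗∗), ℓ_0 contains an odd number of edges of some cluster.

There are only finitely many W-orbits of edge sets of bounded diameter in T^W. We may therefore translate ε_k and E_k by elements of W, and pass to a further subsequence, so that this cluster is a fixed set E. Statement (∗∗) remains true, and the edges of E_k∖E leave every bounded set.

The leaves in Ω that contain an odd number of edges of E form an open set. It is nonempty, because it contains a W-translate of ℓ_0. By (∗), we can choose M+2 leaves in it with no common endpoints. Their pairwise intersections in T are bounded.

For large k, each edge of E_k∖E lies on at most one chosen leaf. So two chosen leaves avoid E_k∖E, and by (∗∗) both cross ε_k. These two leaves share a lift of e_k in G̃_k, and hence a segment of length |e_k| in T. For large k this is impossible, by (1). ∎

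The next lemma is a relative form of a classical fact about cyclic splittings of free groups, due to Shenitzer and Swarup. The proof is the usual folding argument.

**Lemma 5.3.** *Let Σ be a free splitting of W. Let Z be the tree of a nontrivial one-edge splitting of W over ⟨c⟩ ≠ 1 in which the vertex stabilisers of Σ are elliptic. Then c and the vertex stabilisers of Σ are elliptic in a common free splitting of W.*

*Proof.* Consider free splittings Σ* of W in which the vertex stabilisers of Σ are elliptic, and which admit an equivariant map h: Σ* → Z sending edges to edges. One exists: map Σ equivariantly to Z, collapse the edges sent to points, and subdivide the others. Choose Σ* with the fewest edge orbits.

If h were injective, it would be an isomorphism, because Z has one edge orbit. This is impossible, since Z has nontrivial edge stabilisers. So two distinct edges a and a′ with a common origin have the same image.

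If a and a′ were in different orbits, folding them equivariantly would keep the edge stabilisers trivial and reduce the number of edge orbits. So a′ = ga for some g ≠ 1. This equality respects orientations, because Z has no inversions.

Thus g fixes the origin of a, and also fixes the edge h(a). A conjugate of a nontrivial power of c is therefore elliptic in Σ*. Hence so is c. ∎

**Proposition 5.4.** *Suppose L dominates both L′ and L″, where L′ = L″ is allowed. Then there is a nontrivial element c, conjugate into A(L), such that {c,A(L′)} and {c,A(L″)} are both separable.*

*Proof.* Proposition 4.1, applied to L′ and to L″, gives free splittings Σ′ and Σ″ of the same group W.

Consider the actions of W on the trees U_k built from the domination of L′. By Lemma 5.2, all but finitely many of their length functions are nonzero. Apply (CM) to obtain scaling factors μ_k and a limiting ℝ-tree. Lemma 5.2 forces μ_k → ∞. By Lemma 5.1, every peripheral element of W is then elliptic in the limit.

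By Proposition 4.1(b)(i), every element of every vertex stabiliser of Σ′ or Σ″ is elliptic in the limit. These stabilisers are finitely generated, so each fixes a point, by Serre's lemma. They fall into finitely many conjugacy classes. By (R), they are all elliptic in a nontrivial one-edge splitting Z of W over a cyclic group.

If the edge group is trivial, let c be any nontrivial element elliptic in Z. One exists because W has rank at least two. Otherwise let c generate the edge group, and apply Lemma 5.3 to Σ′ and to Σ″.

In either case, c satisfies the hypothesis of Proposition 4.1(b)(ii) for both Σ′ and Σ″. This gives the two separability statements. Finally, c ∈ W is conjugate into A(L) by Proposition 4.1(a). ∎

### Proof of Theorem B

Given a chain, the axes of its elements are lines of the required kind, by (W).

Conversely, suppose the lines λ_i are given. Choose a minimal lamination L_i in the closure of Fλ_i. Consecutive unions are thin, the first lamination lies in Λ(P), and the last lies in Λ(Q). Deleting consecutive repetitions leaves a sequence L_0,…,L_s with s ≤ m, with the same properties and with consecutive terms distinct.

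For each i, choose a nontrivial element c_i, conjugate into A(L_i), as follows.

- If L_i dominates one or both of its neighbours, apply Proposition 5.4 to the neighbours it dominates.
- If L_i is periodic, and so dominates nothing, take an element whose axis lies in L_i.
- Otherwise, take any nontrivial element of A(L_i).

Let i and j be consecutive indices. By Proposition 3.1, either {A(L_i),A(L_j)} is separable, or one lamination dominates the other. If L_i dominates L_j, then {c_i,A(L_j)} is separable by construction, and symmetrically. In every case {c_i,c_j} is separable.

If P is a free factor, then A(L_0), and hence c_0, is conjugate into P. If P is cyclic, then L_0 = Λ(P) is periodic, and a nontrivial power of c_0 is conjugate into P. The same holds for c_s and Q. Replacing the end elements by suitable powers gives a chain of length s.

Since c_0 lies in a proper free factor, we may repeat it to obtain a chain of length m. ∎

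## 6. The algorithm

For anchors P and Q, let δ(P,Q) be the least length of a chain between them. It is finite, because FF_n is connected and elements chosen from adjacent vertices form a separable pair.

**Proposition 6.1.** *The number δ(P,Q) is computable from n and generators of P and Q.*

*Proof.* It suffices to decide, for each m, whether a chain of length m exists.

Existence is semidecidable. Enumerate tuples of elements, together with the bases, conjugators and expressions that witness the conditions defining a chain.

We now show that nonexistence is semidecidable. For a basis Y, let C_Y be the sum of the Y-lengths of the elements of X. Given a finite reduced X-word w, rewrite it as a reduced Y-word and delete C_Y letters from each end, leaving the empty word if it is too short. Let Wh_Y(w) be the graph on Y^{±1} with an edge {x^{−1},y} for each subword xy of what remains. This graph is computable and has two properties.

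1. If w labels a segment of a line λ in T, then Wh_Y(w) ⊂ Wh_Y(λ). To see this, apply Lemma 2.1(a) to the X-rose, subdivided and mapped to the Y-rose. In the Cayley tree of Y, the endpoints of the segment lie within C_Y of λ. So the trimmed geodesic between them lies on λ.

2. If w_N label segments of T whose endpoints converge to the two ends of λ, then Wh_Y(λ) ⊂ Wh_Y(w_N) for large N. Indeed, the trimmed geodesics eventually contain any given segment of λ in the Cayley tree of Y.

Effectively enumerate all bases as Y_1,Y_2,…. Call a tuple (w_0,…,w_m) of reduced X-words of length 2N *admissible at level N* if:

- w_0 can be read along a path in core(P), and w_m along a path in core(Q); and
- for all 1 ≤ i ≤ m and j ≤ N, the graph Wh_{Y_j}(w_{i−1}) ∪ Wh_{Y_j}(w_i) is not 2-connected.

Whether such a tuple exists is a finite check.

If a chain exists, then subwords of its axes give admissible tuples at every level, by (W) and property 1.

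Conversely, suppose admissible tuples exist at every level. Realise their words as segments of T with midpoint 1. Along a subsequence these segments converge to lines λ_0,…,λ_m. Since the core graphs are finite, λ_0 ∈ Λ(P) and λ_m ∈ Λ(Q). By property 2, every consecutive pair is thin. Theorem B now gives a chain of length m.

Thus no chain of length m exists if and only if some level has no admissible tuple. Running the two searches in parallel decides the question. ∎

It remains to recover d from δ. Given a nontrivial proper free factor H, compute a basis y_1,…,y_r of H and put h = y_1²⋯y_r².

The support of every nontrivial power of h is H. This is clear for r = 1. For r ≥ 2, the Whitehead graph of h in this basis is a cycle through all 2r vertices, so (W) shows that no such power lies in a proper free factor of H.

Define a set 𝒪(H) of anchors with costs. It contains (H,1), and it also contains (⟨h⟩,0) if rank H ≤ n−2. Put

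$$D(H,K)=\min\{\,2\delta(P,Q)+\alpha+\beta \;:\; (P,\alpha)\in\mathcal O(H),\ (Q,\beta)\in\mathcal O(K)\,\}.$$

**Lemma 6.2.** *For distinct vertices H and K of FF_n,*

$$D(H,K)\le d(H,K)\le\max\{3,\,D(H,K)\}.$$

*Proof.* Along a geodesic from H to K the inclusions alternate in direction, since two consecutive inclusions in the same direction could be shortened to one. Call a vertex of the geodesic *low* if it is smaller than its neighbours on the geodesic.

Choose a nontrivial element in each low vertex. Successive low vertices lie in a common proper free factor, so these elements form a chain, of length m say.

If H is low, then rank H ≤ n−2. In that case choose h as its element and use (⟨h⟩,0). Otherwise the first low vertex is conjugate into H, and we use (H,1). Do the same at K. The geodesic has length 2m+α+β, which proves the first inequality.

For the second inequality we use the following observation.

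(†) If {A,B} is a separable pair of nontrivial free factors and rank A + rank B < n, then d(A,B) ≤ 2.

Indeed, take a decomposition F = U∗V witnessing separability. Either both factors are conjugate into the same side, or, after conjugation and relabelling, A ≤ U and B ≤ V. In the second case A∗B is a proper free factor containing both.

Let c_0,…,c_m be a chain realising D(H,K), with costs α and β. Let C_i be the support of c_i. These are proper free factors, and consecutive ones form separable pairs. Up to conjugacy, C_0 = H if α = 0, and C_0 ≤ H if α = 1. The same holds for C_m and K. If m = 0, it follows that d(H,K) ≤ α+β.

Suppose m ≥ 1. Let B_i be a rank one free factor of C_i, except that B_0 = H if α = 0, and B_m = K if β = 0. Since n ≥ 3, observation (†) applies to every consecutive pair, unless m = 1 and α = β = 0. Outside that case we get d(H,K) ≤ 2m+α+β.

In the remaining case, apply (†) to H and a rank one free factor of K. This gives d(H,K) ≤ 3. ∎

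**Proof of Theorem A.** First decide whether d(H,K) is 0, 1 or 2, by comparing core graphs and using [A, §6]. If it is none of these, Lemma 6.2 gives

$$d(H,K)=\max\{3,\,D(H,K)\},$$

which is computable by Proposition 6.1. To find a geodesic, enumerate paths of that length, with bases and conjugators witnessing each inclusion, until one joins H to K. ∎

**Proof of Corollary C.** The ellipticity graph is bipartite. Its vertices are the nontrivial conjugacy classes and the decompositions F = U∗V with U,V ≠ 1, taken up to conjugacy and interchange of the factors. A class is adjacent to a decomposition if it meets U or V.

Nonseparable classes are isolated vertices and can be recognised [St99, BK]. To a separable class [g] assign the anchor ⟨g⟩, and to a decomposition assign the two anchors U and V. Given two distinct non-isolated vertices, let m be the least value of δ between an anchor of one and an anchor of the other.

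An element has the same neighbours as its nontrivial powers. So the distance is 2·max{1,m} for two classes, 2m+1 for a class and a decomposition, and 2m+2 for two decompositions. Proposition 6.1 computes m.

For the second statement, fix an integer κ such that FF_n satisfies the four-point hyperbolicity condition with constant κ [BF14]. Given φ ∈ Out(F), fix a vertex H and put a_j = d(H,φ^jH). These numbers are computable by Theorem A. By subadditivity and [O, Theorem 1.1], the stable translation length τ(φ) = lim a_j/j satisfies

$$\frac{a_{2j}-a_j-2\kappa}{j}\le\tau(\varphi)\le\frac{a_j}{j}.$$

Both bounds converge to τ(φ), so we compute them until they are as close as required. ∎
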